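\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Decay estimates with time-periodic potentials]{Decay estimates for Schr\"odinger equations with time-periodic potentials in dimensions one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

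\begin{document}

\begin{abstract}
We study the time decay of the propagator $U(t,s)$ of
$$i\partial_tu=\big(-\Delta+V(t,x)\big)u,\qquad x\in\R^n,\quad n=1,2,$$
where $V$ is real, smooth and periodic in $t$, rapidly decaying in $x$, and of arbitrary size. Let $P_c(s)$ be the projection that removes the Floquet bound states. In dimension one we prove the optimal estimate
$$\|U(t,s)P_c(s)\|_{L^1\to L^\infty}\lesssim|t-s|^{-\frac n2}$$
for every such potential, with no spectral assumption. In dimension two we prove that it holds if and only if the Floquet operator has no $p$-wave resonance. In particular, it holds for all coupling constants outside a discrete set. Embedded and threshold eigenvalues are allowed in both dimensions.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We are concerned with the periodically forced Schr\"odinger equation
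\begin{equation}\label{eq}
i\partial_tu=\big(-\Delta+V(t,x)\big)u,\qquad (t,x)\in\R\times\R^n,\quad n=1,2.
\end{equation}
Throughout, $V$ is real, measurable in $x$ and smooth in $t$, and
\begin{equation}\label{V}
V(t+2\pi,x)=V(t,x),\qquad |\partial_t^lV(t,x)|\le C_{l,N}\la x\ra^{-N}\quad\text{for all }l,N\ge0,
\end{equation}
where $\la x\ra=(1+|x|^2)^{1/2}$. Any other period is reduced to $2\pi$ by scaling. Let $U(t,s)$ be the unitary propagator of \eqref{eq}. For $V=0$ its kernel is explicit, and
\begin{equation}\label{free}
\|e^{i(t-s)\Delta}\|_{L^1\to L^\infty}\lesssim|t-s|^{-\frac n2}.
\end{equation}

For $V\ne0$, the eigenfunctions of $U(s+2\pi,s)$ generate solutions that do not decay. Let $P_d(s)$ be the orthogonal projection onto their closed span, and let $P_c(s)=1-P_d(s)$. Then $U(t,s)P_c(s)=P_c(t)U(t,s)$. The problem is to decide whether $U(t,s)P_c(s)$ obeys \eqref{free}.

The existing theory for time-dependent potentials concerns mainly $n\ge3$, where $|t|^{-n/2}$ is integrable at infinity. For $n\le2$ the free resolvent is unbounded at zero energy, so even a small potential cannot be treated by iterating Duhamel's formula. In addition, the forcing changes the energy of a particle by arbitrary integers. Every integer therefore becomes a threshold, and slow particles are coupled to fast ones. To our knowledge the problem has remained open in both dimensions, even for small $V$. We solve it for the class \eqref{V}.

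\subsection{Main results}
We write $A\lesssim B$ if $A\le CB$ with a constant $C$ that may depend on $V$. On the line there is no obstruction to dispersion.

\begin{theorem}\label{thm1}
Let $n=1$ and assume \eqref{V}. Then $P_d(s)$ has finite rank, and for all $t\ne s$,
\begin{equation}\label{main1}
\|U(t,s)P_c(s)\|_{L^1\to L^\infty}\lesssim|t-s|^{-\frac12}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem1}
We record two consequences.
\begin{itemize}
\item[(i)] By the theorem of Keel and Tao \cite{KT}, applied to $U(t,0)P_c(0)$, we have the global Strichartz estimates
$$\|U(t,0)P_c(0)\varphi\|_{L^q(\R;L^r)}\lesssim\|\varphi\|_{L^2},\qquad \tfrac2q+\tfrac nr=\tfrac n2,\quad q>2,\quad 2\le r\le\infty.$$
\item[(ii)] The theorem applies to the AC Stark Hamiltonian $-\Delta+F(t)\cdot x+V_0(x)$, where $V_0$ is a real Schwartz function and $F$ is smooth and periodic with mean zero. Choose periodic $p,c$ with $p'=-F$ and $c'=2p$. The substitution $u=e^{ip\cdot x-i\int|p|^2dt}\,v(t,x-c(t))$ preserves all Lebesgue norms and gives \eqref{eq} with $V=V_0(x+c(t))$.
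\end{itemize}
\end{remark}

In the plane there is exactly one obstruction. Put $\T=\R/2\pi\Z$. A \emph{$p$-wave resonance} is a distributional solution $u$ of \eqref{eq} on $\T\times\R^2$ such that
$$u-\frac{a\cdot x}{\la x\ra^2}\in L^2(\T\times\R^2)\qquad\text{for some }a\in\C^2\setminus\{0\}.$$

\begin{theorem}\label{thm2}
Let $n=2$ and assume \eqref{V}. Then $P_d(s)$ has finite rank. The estimate
\begin{equation}\label{main2}
\|U(t,s)P_c(s)\|_{L^1\to L^\infty}\lesssim|t-s|^{-1},\qquad t\neq s,
\end{equation}
holds if and only if there is no $p$-wave resonance.
\end{theorem}

\begin{remark}
We comment on the scope of this statement.
\begin{itemize}
\item[(i)] If $\kappa V$, $\kappa\in\R$, has a $p$-wave resonance, then $\kappa\neq0$ and $-1/\kappa$ is an eigenvalue of a fixed compact operator; see Lemma \ref{lem-ker}. Hence \eqref{main2} holds for all small $\kappa$, and for all $\kappa$ outside a discrete set.
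\item[(ii)] In the absence of $p$-wave resonances, Remark \ref{rem1} remains valid for $n=2$. Rotating Schwartz potentials also satisfy \eqref{V}.
\item[(iii)] No regularity in $x$ is required. We have not tried to minimize the decay in $x$ or the smoothness in $t$.
\end{itemize}
\end{remark}

\subsection{Further remarks and background}

\subsubsection{Static potentials}
The $L^1\to L^\infty$ estimate for $n\ge3$ goes back to Journ\'e, Soffer and Sogge \cite{JSS}. On the line it was proved by Weder \cite{We} and by Goldberg and Schlag \cite{GS}. In the plane it was proved by Schlag \cite{Sc} when zero is regular, and by Erdo\u gan and Green \cite{EG} in the presence of an $s$-wave resonance. The underlying threshold expansions are due to Murata \cite{Mu} and to Jensen and Nenciu \cite{JN}. These works need much less decay than \eqref{V}. For recent results on the endpoint behavior of the wave operators in these dimensions, see \cite{HY,CMY}.

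\subsubsection{Time-dependent potentials}
Rodnianski and Schlag \cite{RS} proved the dispersive estimate for small time-dependent potentials in $\R^3$. Further three-dimensional results can be found in \cite{Be,SW}, and the survey \cite{Sc2} discusses the subject. For large periodic potentials, the closest works are those of Galtbayar, Jensen and Yajima \cite{GJY}, who obtained threshold expansions and local decay in $\R^3$, and of Goldberg \cite{Go}, who obtained Strichartz estimates for $n\ge3$. In low dimensions, ionization was analyzed for a periodically driven point interaction on the line in \cite{CCLR}. Small time-dependent perturbations of a static planar operator were treated in \cite{KZ}, in weighted $L^2$ and in $L^p$ with $p<\infty$.

\subsubsection{The origin of the method}
We follow the scheme that Chen, Li, Soffer and Yao \cite{CLSY} used for the beam equation; see also \cite{LSY}. The singular coefficients of a threshold expansion have vanishing moments. Taylor's formula for the free kernel turns these into powers of the energy that offset the singularity. A Littlewood--Paley decomposition, in which only boundedly many pieces are stationary, then gives the sharp rate.

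In the periodic problem vanishing moments are not enough. The singular coefficients must also annihilate the plane waves of infinitely many open channels. We derive all these conditions from a single flux inequality. We also use the Floquet formalism of Howland \cite{Ho} and Yajima \cite{Ya}, and the device of damping the bound states, as in \cite{Be}. Phases like those of Section \ref{sec-high} appear in \cite{RS}.

\subsection{Outline of the proof}
Let $L^2_N=\la x\ra^{-N}L^2(\R^n)$, $\cH_N=L^2(\T;L^2_N)$ and $\cH=\cH_0$. The measure on $\T$ is normalized, and inner products are antilinear in the first entry. We expand $u=\sum_ke^{-ikt}u_k$, and write $A_{kj}$ for the entries of an operator $A$ with respect to these modes. The constant function $1$ on $\T\times\R^n$ is denoted by $\one$.

The Floquet operator $K=-i\partial_t-\Delta+V$ is self-adjoint on $\cH$, and by \cite{Ho,Ya},
\begin{equation}\label{How}
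(e^{-i\sigma K}u)(t)=U(t,t-\sigma)u(t-\sigma).
\end{equation}
Moreover, $u\mapsto u(s)$ identifies $\ker(K-E)$ with $\ker(U(s+2\pi,s)-e^{-2\pi iE})$. With $R_0(z)=(-\Delta-z)^{-1}$, the free Floquet resolvent is
$$\cR_0(z)=\operatorname{diag}\big(R_0(z+k)\big)_{k\in\Z}.$$

We replace $V$ by $W=V-i\Gamma$, where $\Gamma\ge0$ damps the bound states. For $\Im z>0$,
\begin{equation}\label{res}
\cR_W(z):=(K-i\Gamma-z)^{-1}=\cR_0-\cR_0T\cR_0,\qquad T(z)=(1+W\cR_0(z))^{-1}W.
\end{equation}
At real $z=E$ we always mean boundary values from above. The evolution is recovered from the Fourier transform of $\cR_W(E)$.

Fix an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ on $[-\frac14,\frac14]$, and set
$$\Xi(E)=\operatorname{diag}\big(1-\chi(E+k)\big),\qquad \cR^\sharp=\Xi\cR_0,\qquad T^\sharp=\sum_{m=0}^5(-1)^mW(\cR^\sharp W)^m.$$
Then
\begin{equation}\label{split}
\cR_W=\cR_0-\cR^\sharp T^\sharp\cR^\sharp-\cE,\qquad \cE=\cR_0D\cR_0,\qquad D=T-\Xi T^\sharp\Xi.
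\end{equation}
The middle term is the high energy part. It is explicit and has no threshold singularity. The term $\cE$ is the low energy part. It is singular at the integers, but its entries are summable over all pairs of modes.

Section \ref{sec-free} treats the free kernel and two oscillatory integrals. Sections \ref{sec-low} and \ref{sec-high} treat the low and high energy parts, and Section \ref{sec-proof} combines them. The spectral results stated in Section \ref{sec-exp} are proved in the Appendix.

\section{Estimates for the free case}\label{sec-free}

For $\Im z\ge0$, let $\lambda=\sqrt z$ lie in the closed first quadrant. We write $a=O_2(m)$ if
$$|(z\partial_z)^la|\lesssim m,\qquad l=0,1,2,$$
uniformly in all other parameters. The notation is also used for real $z=E$ and for functions with values in a normed space.

\subsection{The free resolvent}
We use the following standard facts \cite{Ag,Mu}. Here $c>0$ is fixed and the Fourier transform is unitary.
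\begin{itemize}
\item[(F1)] If $N>l+\frac12$, then $R_0(z):L^2_N\to L^2_{-N}$ is compact and of class $C^l$ on $\{\Im z\ge0,\ |z|\ge c\}$, and $\|\partial_z^lR_0(z)\|\lesssim\la z\ra^{-1/2}$.
\item[(F2)] For $E>0$, $\Im\la\rho,R_0(E)\rho\ra=\frac{\pi}{2\sqrt E}\int_{|\xi|^2=E}|\hat\rho|^2$. If $E\ge c$ and this integral vanishes, or if $E\le-c$, then $\|R_0(E)\rho\|_{L^2_N}\lesssim\la E\ra^{C_N}\|\rho\|_{L^2_{N+1}}$ for all $N\ge0$.
\end{itemize}
The dependence on $E$ in (F2) follows from the cases $E=\pm1$ by scaling.

The kernel of $R_0(z)$ is a function $R_0(z;r)$ of $r=|x-y|$. It equals $\frac i{2\lambda}e^{i\lambda r}$ for $n=1$ and $\sH(\lambda r)$ for $n=2$, where $\sH=\frac i4H_0^{(1)}$. We have
\begin{equation}\label{Hsmall}
\sH(\zeta)=c_0-\frac{\log\zeta}{2\pi}+\sH_1(\zeta),\qquad \sH_1(\zeta)=\sum_{l\ge1}\zeta^{2l}(a_l+b_l\log\zeta),\qquad b_1=\frac1{8\pi}.
\end{equation}
In the closed first quadrant, $e^{-i\zeta}\sH(\zeta)=O(|\zeta|^{-1/2})$, and the same holds for $e^{-i\zeta}\sH'(\zeta)$ when $|\zeta|\ge\frac14$. These bounds are stable under $\zeta\partial_\zeta$. Hence $|(\zeta\partial_\zeta)^l\sH_1'(\zeta)|\lesssim\la\zeta\ra^l$. In both dimensions, for real $E\ne0$,
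\begin{equation}\label{symb}
R_0(E;r)=e^{ir\Re\sqrt E}\,O_2\big(|E|^{\frac{n-3}4}r^{-\frac{n-1}2}\big).
\end{equation}
As $z\to0$ we have $R_0(z;r)=g(z)+G_0(r)+o(1)$, where
$$g=\frac i{2\lambda},\quad G_0=-\frac r2\quad(n=1),\qquad g=c_0-\frac{\log\lambda}{2\pi},\quad G_0=-\frac{\log r}{2\pi}\quad(n=2).$$
The operator with kernel $G_0(|x-y|)$ is also denoted by $G_0$.

Let $0<\delta\le\frac14$, and let $E$ range over one of the intervals
$$I_0=[-\delta,\delta],\qquad I_1=[\delta/2,1-\delta/2].$$
A mode $j$ is \emph{open} if $E+j>0$ on the whole interval, and \emph{closed} if $E+j<0$ there. The only other case, $j=0$ on $I_0$, is the \emph{threshold} mode. For $y\in\R^n$ put
$$f_y(w)=R_0(E+j;|w-y|),\qquad r_y=\la y\ra,\qquad e_y=e^{ir_y\Re\sqrt{E+j}}.$$
Let $\omega_y$ be $r_y^{-(n-1)/2}$, $1$ or $(1+|\lambda|r_y)^{-(n-1)/2}$ in the open, closed and threshold cases respectively. Functions of $w$ are measured in $L^2_{-10}$ unless a pointwise bound is displayed.

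\begin{lemma}\label{lem-Taylor}
The following statements hold uniformly in $j$ and $y$.
\begin{itemize}
\item[(i)] If $j$ is open or closed, then $\|\partial_E^l(e_y^{-1}f_y)\|\lesssim\omega_y$ for $l\le2$. If $n=1$, $E\in I_0$, $j\ge1$ and $\pm y\ge0$, then for a scalar $a=O_2(1)$,
$$f_y=e_y\big(a\,e^{\mp i\sqrt j\,w}+O_2(|E|)\big)+O_2(1).$$
\item[(ii)] In the threshold mode write $f_y=\alpha_y+\beta_y$, where $\alpha_y=R_0(E;r_y)$ does not depend on $w$. If $n=1$, then $\alpha_y=e_yO_2(|\lambda|^{-1})$ and $\beta_y=e_yO_2(1)$.
\item[(iii)] In the threshold mode with $n=2$, put
$$\chi_y=\chi(r_y^2E),\qquad \ell_y=\frac{\log r_y}{2\pi},\qquad L_y=\chi_y\,(g-\ell_y),\qquad m_y(w)=\la w\ra^4\big(1+|w-y|^{-\frac12}\big).$$
Then $L_y=e_yO_2(|g|\omega_y)$ and
$$\alpha_y=L_y+e_yO_2(\omega_y),\qquad \beta_y=\chi_y\beta_y^0+e_yO_2(|\lambda|\omega_ym_y),$$
where $\beta^0_y$ does not depend on $E$ and $|\beta_y^0|\lesssim m_y/r_y$. In particular $\beta_y=e_yO_2(\omega_ym_y)$. Also $\|m_y\|\lesssim1$.
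\end{itemize}
\end{lemma}

\begin{proof}
We use repeatedly that $\big||w-y|-r_y\big|\le2\la w\ra$.

(i) The first bound follows from \eqref{symb} and the inequality
$$|w-y|^{-1/2}\lesssim r_y^{-1/2}\la w\ra^{1/2}(1+|w-y|^{-1/2}).$$
For the second, let $q=\sqrt{E+j}$. The function $f_y-\frac i{2q}e^{iq|y|\mp iqw}$ is supported in $|w|\ge|y|$, so it is $O_2(\la w\ra^2)$. Also $e^{\mp iqw}-e^{\mp i\sqrt jw}=O_2(|E|\la w\ra^2)$.

(ii) This follows from $\beta_y=-\frac12\int_{r_y}^{|w-y|}e^{i\lambda s}ds$.

(iii) On the support of $\chi_y$ we have $e_y^{\pm1}=O_2(1)$, $\omega_y\approx1$ and $\ell_y\lesssim|g|$. The claims on $L_y$ and $\alpha_y$ then follow from \eqref{Hsmall} and \eqref{symb}.

Let $\beta_y^0=-\frac1{2\pi}\log(|w-y|/r_y)$. If $|w-y|\ge r_y/2$, it is $O(\la w\ra/r_y)$. Otherwise $r_y\lesssim\la w\ra$, and $|\beta_y^0|\lesssim(r_y/|w-y|)^{1/2}\lesssim m_y/r_y$. On the support of $\chi_y$,
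$$\beta_y-\beta_y^0=\lambda\int_{r_y}^{|w-y|}\sH_1'(\lambda s)\,ds=O_2(|\lambda|\la w\ra^3).$$

On the support of $1-\chi_y$ we have $|\lambda|r_y\ge\frac12$. If $|w-y|\ge r_y/2$, then
$$\beta_y=\lambda\int_{r_y}^{|w-y|}\sH'(\lambda s)ds=e_yO_2(|\lambda|\omega_y\la w\ra^3).$$
Otherwise $|\lambda|^{-1}\lesssim r_y\lesssim\la w\ra$. For $s=r_y$ and for $s=|w-y|$, \eqref{symb} then gives
$$\sH(\lambda s)=e_yO_2\big(\la w\ra^2(|\lambda|s)^{-1/2}\big)=e_yO_2(|\lambda|\omega_ym_y).\qedhere$$
\end{proof}

\subsection{Two oscillatory integrals}
We recall van der Corput's lemma \cite[Chapter VIII]{St}. On an interval, $|\int e^{i\phi}a|$ is bounded by a constant times $\|a\|_\infty+\|a'\|_1$, multiplied by $(\inf|\phi'|)^{-1}$ if $\phi'$ is monotone, or by $(\inf|\phi''|)^{-1/2}$.

\begin{lemma}\label{lem-osc}
Let $I$ be $I_0$ or $I_1$, let $\sigma>0$, $\mu\ge1$ and $r_0,r_1,r_2\ge0$, and suppose $\delta/2\le E+k_i\le\mu$ on $I$ for $i=1,2$. Put
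$$\phi(E)=-\sigma E+r_0\Re\sqrt E+r_1\sqrt{E+k_1}+r_2\sqrt{E+k_2}.$$
Let $a\in C^2(\R\setminus\{0\})$ be supported in $I$. Assume that
$$a=O_2\big((1+|E|^{1/2}r_0+r_1+r_2)^{-\frac{n-1}2}\big),$$
or else that $n=1$, $r_1=r_2=0$ and $a=O_2(|E|^{-1/2})$. Then $|\int e^{i\phi}a\,dE|\lesssim\mu\,\sigma^{-n/2}$.
\end{lemma}

\begin{proof}
Treat $E>0$ and $E<0$ separately, and decompose $a$ smoothly into pieces supported where $|E|\approx2^N$.

\emph{Case 1: $r_1+r_2\le\delta\sigma/4$.} The last two terms of $\phi$ contribute at most $\sigma/4$ to $\phi'$. Call a piece stationary if $E>0$ on it and $r_0/(2\sqrt E)\in[\sigma/4,2\sigma]$ at some point of it. There are boundedly many such pieces. On each of them $|\phi''|\gtrsim\sigma2^{-N}$, while the amplitude has size at most $2^{-N/2}$ if $n=1$ and $(\sigma2^N)^{-1/2}$ if $n=2$. So each contributes $O(\sigma^{-n/2})$.

On the other pieces, $\sigma+|E\phi''|+|E^2\phi'''|\lesssim|\phi'|$. Estimating directly, or integrating by parts twice, we bound their sum by
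$$\sum_N2^{nN/2}(1+\sigma2^N)^{-2}\lesssim\sigma^{-n/2}.$$

\emph{Case 2: $r_1+r_2>\delta\sigma/4$.} Now $a=O_2(\sigma^{-(n-1)/2})$ and $-\phi''\gtrsim\theta:=\sigma\mu^{-3/2}$. Thus $|\phi'(E)|\gtrsim\theta|E-E_*|$, where $E_*$ is the zero of $\phi'$ or a suitable endpoint. The boundedly many pieces with $2^N\approx|E_*|$ contribute $O(\theta^{-1/2}\sigma^{-(n-1)/2})$. So do the others, because $|\phi'|\gtrsim\theta2^N$ on them and
$$\sum_N\min\{2^N,(\theta2^N)^{-1}\}\lesssim\theta^{-1/2}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem-log}
Let $F\in C^2(\R\setminus\{0\})$ vanish for large $|E|$, and suppose that
\begin{equation}\label{logcond}
|EF'(E)|+|E^2F''(E)|+|F(E)-F(-E)|\lesssim1.
\end{equation}
Then $|\int e^{-i\sigma E}F\,dE|\lesssim\sigma^{-1}$ for all $\sigma>0$.
\end{lemma}

\begin{proof}
By \eqref{logcond}, $|F(E)-F(1/\sigma)|\lesssim1+|\log|\sigma E||$. Hence $F_1=\chi(\sigma E)(F-F(1/\sigma))$ has $L^1$ norm $O(\sigma^{-1})$. The function $F-F_1$ belongs to $C_c^2(\R)$. Its second derivative is $O(E^{-2})$ and vanishes for $|E|\le1/(4\sigma)$. Two integrations by parts finish the proof.
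\end{proof}

\section{Low energy decay estimates}\label{sec-low}

\subsection{Asymptotic expansions near the thresholds}\label{sec-exp}
Call $u$ \emph{rapidly decreasing} if $\|u_k\|_{L^2_N}\le C_N\la k\ra^{-N}$ for every $N$. If $u$ and $\Delta u$ are rapidly decreasing, then so is $\nabla u$, and Sobolev's inequality gives $|u_k(x)|\le C_N\la k\ra^{-N}\la x\ra^{-N}$.

For $E_0\in[0,1)$ let $\cN(E_0)=\ker(K-E_0)$. When $n=2$ and $E_0=0$, we enlarge this space by including all $p$-wave resonances.

\begin{proposition}\label{prop-bound}
Each $\cN(E_0)$ has finite dimension, and only finitely many of these spaces are nonzero. In particular $P_d(s)$ has finite rank. Let $u\in\cN(E_0)$ and $\rho=Vu$.
\begin{itemize}
\item[(i)] If $n=1$ or $E_0\ne0$, then $u$ and $\Delta u$ are rapidly decreasing.
\item[(ii)] If $n=2$ and $E_0=0$, then $u-u_0$ and $\Delta(u-u_0)$ are rapidly decreasing, and
$$u_0=-G_0\rho_0,\qquad \int\rho_0=0,\qquad |u_0|+\la x\ra|\nabla u_0|\lesssim\la x\ra^{-1}.$$
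Moreover, $u\in\cH$ if and only if $\int x\rho_0=0$.
\end{itemize}
\end{proposition}

Put $d_{kj}=\la j\ra^{-3}\la k-j\ra^{-3}$, and define
$$\|A\|_{(N)}=\sup_{j,k}\la k-j\ra^N\|A_{kj}\|_{L^2_{-N}\to L^2_N},\qquad \|A\|_{d}=\sup_{j,k}d_{kj}^{-1}\|A_{kj}\|_{L^2_{-10}\to L^2_{10}}.$$

\begin{theorem}\label{thm-exp}
Let $W=V-i\Gamma$, where $\Gamma\ge0$ and $\|\Gamma\|_{(N)}<\infty$ for all $N$. Suppose that $\Gamma$ is injective on $\cN(E_0)$. Then $T(z)$ extends continuously to all $z\ne E_0$ near $E_0$ with $\Im z\ge0$, and the following statements hold in every norm $\|\cdot\|_{(N)}$.
\begin{itemize}
\item[(i)] If $E_0\ne0$, then $T$ extends smoothly to $E_0$.
\item[(ii)] If $E_0=0$ and $n=1$, then
$$T=\lambda^{-1}T_{-1}+T_0+O_2(|\lambda|).$$
For each plane wave $\eta=e^{-ikt\pm i\sqrt k\,x}$ with $k\ge0$, including $\eta=\one$,
\begin{equation}\label{cancel}
T_{-1}\eta=T_{-1}^*\eta=0,\qquad \la\one,T_0\eta\ra=\la\eta,T_0\one\ra=0.
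\end{equation}
\item[(iii)] If $E_0=0$ and $n=2$, then
$$T=T_0-\frac{\gamma}{1+\tau\gamma}\,\rho\,\la\rho',\cdot\,\ra+O_2(|\lambda|^{1/2}),$$
where $\gamma=g-i$, $\rho=T_0\one$, $\rho'=T_0^*\one$ and $\tau=\la\one,T_0\one\ra$. If $\tau=0$, then
\begin{equation}\label{nonrad}
\widehat{\rho_k}=\widehat{\rho'_k}=0\quad\text{on the circle }|\xi|^2=k,\qquad k\ge1.
\end{equation}
\end{itemize}
Furthermore, in case (i) the operator $D(E)$ is $C^2$ in the norm $\|\cdot\|_d$. In cases (ii) and (iii), it has in this norm the same expansion as $T$, with the term $T_0$ replaced by
$$D_0=T_0-(\Xi T^\sharp\Xi)(0).$$
\end{theorem}

Since $\chi(0)=1$, the operators $D_0$ and $T_0$ have the same entries in row $0$ and in column $0$.

\subsection{The estimate of the low energy part}
We now choose the damping. If $n=2$, let $\Pi_0(t)$ be the orthogonal projection onto $\ker(U(t+2\pi,t)-1)$, and let $P_j$ be the one onto $\ker(K-j)$. If $n=1$, put $\Pi_0=P_j=0$. In both cases set
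$$\Pi(t)=P_d(t)-\Pi_0(t),\qquad W=V-i\Pi.$$
The projections $\Pi(t)$ and $\Pi_0(t)$ act on $\cH$ pointwise in $t$. By \eqref{How} they commute with $K$, and $\Pi_0=\sum_jP_j$.

By Proposition \ref{prop-bound}, the kernel of $\Pi_{kj}$ is $O(\la k-j\ra^{-N}\la x\ra^{-N}\la y\ra^{-N})$ for every $N$. So Theorem \ref{thm-exp} applies with $\Gamma=\Pi$ at every $E_0$, except at $E_0=0$ when $n=2$ and $\cN(0)\ne0$.

Fix $\delta$ small. Let $\psi_0$ be an even smooth cutoff supported in $I_0$ and equal to $1$ on $[-\delta/2,\delta/2]$. Choose a smooth $\psi_1$ supported in $I_1$ with $\sum_j(\psi_0+\psi_1)(E-j)=1$.

\begin{theorem}\label{thm-low}
Let $n=1$, or let $n=2$ and assume that there is no $p$-wave resonance. Then for $z$ near $0$ with $\Im z\geq0$,
\begin{equation}\label{dom}
\|\cR_W(z)+z^{-1}P_0\|_{\cH_{10}\to\cH_{-10}}\lesssim|z|^{-1/2},
\end{equation}
and for $\sigma>0$,
\begin{equation}\label{low}
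\sum_{j,k}\sup_{x,y}\Big|\int e^{-i\sigma E}\Big[\psi_1\cE+\psi_0\Big(\cE-\frac{P_0}E\Big)\Big]_{kj}(x,y)\,dE\Big|\lesssim\sigma^{-\frac n2}.
\end{equation}
\end{theorem}

The proof occupies the rest of this section. Near zero, $\cR_0=g\,\one\la\one,\cdot\,\ra+O(1)$ as an operator from $\cH_{10}$ to $\cH_{-10}$. Thus \eqref{dom} follows from Theorem \ref{thm-exp} when $P_0=0$. For \eqref{low} we start from
\begin{equation}\label{kernel}
\cE_{kj}(x,y)=\int f_x\,(D_{kj}f_y)\,dw.
\end{equation}
Here and below, quantities indexed by $x$ belong to the mode $k$, and those indexed by $y$ to the mode $j$.

All our bounds on the $(k,j)$ entry carry a factor $d_{kj}$, which we do not display. Lemma \ref{lem-osc} is applied with $\mu=2+|j|+|k|$, and $\sum_{j,k}\mu\,d_{kj}<\infty$. In that lemma, the threshold phases make up $r_0$, and the open phases give $r_1$ and $r_2$.

\subsubsection{Away from the thresholds}
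On $I_1$, Lemma \ref{lem-Taylor}(i) and Theorem \ref{thm-exp}(i) give $\cE_{kj}=e_xe_yO_2(\omega_x\omega_y)$. Lemma \ref{lem-osc} then bounds the term with $\psi_1$. From now on $E\in I_0$.

\subsubsection{Dimension one}
By Lemma \ref{lem-Taylor}, each of $f_x$ and $f_y$ is a sum of terms of the following types:
\begin{itemize}
\item[(A)] a threshold phase times a scalar $O_2(|\lambda|^{-1})$ times $\one$;
\item[(B)] a vector $O_2(1)$, possibly multiplied by a threshold phase;
\item[(C)] an open phase times $a\eta+O_2(|\lambda|^2)$, where $a=O_2(1)$ is a scalar and $\eta$ is a plane wave as in \eqref{cancel}.
\end{itemize}
We have $D=O_2(|\lambda|^{-1})$. By \eqref{cancel}, this improves to $O_2(1)$ when a plane wave stands on either side of $D$. It improves to $O_2(|\lambda|)$ when $\one$ stands on one side and a plane wave on the other.

Consequently, two terms of types (A) or (B) contribute $O_2(|\lambda|^{-1})$ to \eqref{kernel}, multiplied by threshold phases only. If one of the terms has type (C), the contribution is $O_2(1)$ multiplied by phases. These are the two alternatives in Lemma \ref{lem-osc}, and \eqref{low} follows.

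\subsubsection{Dimension two without a threshold eigenvalue}\label{sec-2d}
Assume $\cN(0)=0$. Call a function of $E\in I_0$ \emph{good} if it is a finite sum of terms
$$e_xe_yO_2(\omega_x\omega_y),\qquad e_xO_2(\omega_x),\qquad e_yO_2(\omega_y),\qquad O_2(1).$$
Call it \emph{logarithmic} if it is $O(|g|)$ and satisfies \eqref{logcond} on $I_0$. After multiplication by $\psi_0$, good terms are covered by Lemma \ref{lem-osc} and logarithmic terms by Lemma \ref{lem-log}. So it suffices to write \eqref{kernel} as a sum of such terms. We use $\equiv$ for equality modulo good terms.

For a nonzero mode put $\alpha_y=0$, $\beta_y=f_y$ and $\chi_y=1$, and likewise for $x$. In every mode, $\beta_y=e_yO_2(\omega_y)$ and $\alpha_y=e_yO_2(|g|\omega_y)$. Hence the error term in Theorem \ref{thm-exp}(iii) gives a good contribution, and $\int\beta_x(D_0)_{kj}\beta_y$ is good. Set
$$b_x=\int\beta_x\rho_k\,dw,\qquad b_y'=\int\overline{\rho_j'}\,\beta_y\,dw.$$
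Then
\begin{equation}\label{frac}
\begin{split}
\cE_{kj}&\equiv\tau\alpha_x\alpha_y+\alpha_xb_y'+b_x\alpha_y-\frac{\gamma(\tau\alpha_x+b_x)(\tau\alpha_y+b_y')}{1+\tau\gamma}\\
&=\frac{\tau\alpha_x\alpha_y+\alpha_xb_y'+b_x\alpha_y-\gamma b_xb_y'}{1+\tau\gamma}.
\end{split}
\end{equation}
We shall use that $Eg'(E)$ is constant and that $|g(E)-g(-E)|=\frac14$. In the threshold mode, we also have $g-\ell_x=O(1)$ on the support of $\partial_E\chi_x$.

\emph{The regular case $\tau\ne0$.} Here $(1+\tau\gamma)^{-1}=O_2(|g|^{-1})$. So only the first term in the last numerator can fail to be good, and it occurs only for $j=k=0$. With $c=\tau^{-1}-i$, Lemma \ref{lem-Taylor}(iii) gives
$$\cE_{00}\equiv\chi_x\chi_y\,Q(g),\qquad Q(g)=\frac{(g-\ell_x)(g-\ell_y)}{g+c}.$$
On the support of $\chi_x\chi_y$ we have $\ell_x+\ell_y\lesssim|g|$. Therefore $Q=O(|g|)$, and $Q'$ and $Q''$ are bounded on the segment joining $g(E)$ and $g(-E)$. Where a derivative falls on a cutoff, $Q=O(1)$. Thus $\chi_x\chi_yQ(g)$ is logarithmic.

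\emph{The $s$-wave case $\tau=0$.} We claim that in every mode
\begin{equation}\label{bx}
b_x=\chi_xb_x^0+e_xO_2(|\lambda|\omega_x),
\end{equation}
where $b_x^0$ is bounded and independent of $E$, and $|b_x^0|\lesssim1/r_x$ if $k=0$. For $k\le0$ this is contained in Lemma \ref{lem-Taylor}.

For $k\ge1$, take $b_x^0=(R_0(k)\rho_k)(x)$. By \eqref{nonrad} and (F2), this is $O(\la k\ra^{-N}\la x\ra^{-N})$ for every $N$. Thus $e_x^{-1}(b_x-b_x^0)$ vanishes at $E=0$ and has two derivatives of size $O(\omega_x)$, which proves \eqref{bx}. The same argument applies to $b_y'$.

The factor $|\lambda|$ in \eqref{bx} absorbs all powers of $g$, so \eqref{frac} becomes
$$\cE_{kj}\equiv L_x\chi_y\,b_y'^{\,0}+\chi_xb_x^0\,L_y-\gamma\chi_x\chi_y\,b_x^0b_y'^{\,0},$$
where $L=0$ in nonzero modes. Each of these terms is logarithmic. Indeed, if a derivative falls on the cutoff inside $L_x$, then $g-\ell_x=O(1)$. If it falls on the cutoff accompanying $b_x^0$, then $|g\,b_x^0|\lesssim(1+\log r_x)/r_x\lesssim1$. The same holds for $y$.

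\subsubsection{Dimension two with a threshold eigenvalue}
It remains to treat $\cN(0)=\ker K\ne0$. These eigenfunctions may decay only like $|x|^{-2}$, so we damp them in a different way.

Let $\Phi:\C^p\to\cH$ be an isometry onto $\ker K$. Choose $X:\C^p\to\cH$ with rapidly decreasing range and $X^*\Phi=1$. Theorem \ref{thm-exp} applies at $E_0=0$ to $\widetilde W=W-iXX^*$. Let $\widetilde T$ and $\widetilde\cR$ be the corresponding operators \eqref{res}.

The entries of $XX^*$ decay rapidly in both indices. Hence $\widetilde T-\Xi T^\sharp\Xi$ has the expansion stated for $D$, even though $T^\sharp$ is built from $W$. By Section \ref{sec-2d}, the entries of
$$\widetilde\cE=\cR_0-\cR^\sharp T^\sharp\cR^\sharp-\widetilde\cR$$
are sums of good and logarithmic terms.

Since $(K-i\Pi-iXX^*-z)\Phi=-iX-z\Phi$, we have $\widetilde\cR X=i(\Phi+z\widetilde\cR\Phi)$. Similarly $X^*\widetilde\cR=i(\Phi^*+z\Phi^*\widetilde\cR)$. Put
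$$q=\Phi^*\widetilde\cR\Phi,\qquad Y=\widetilde\cR\Phi-\Phi q,\qquad Y'=\Phi^*\widetilde\cR-q\Phi^*.$$
Then $X^*\widetilde\cR X-i=-z(1+zq)$. The identity $\cR_W=\widetilde\cR-\widetilde\cR X(X^*\widetilde\cR X-i)^{-1}X^*\widetilde\cR$ therefore becomes
\begin{equation}\label{pole}
\cR_W+\frac{P_0}z=\widetilde\cR-\Phi q\Phi^*-\Phi Y'-Y\Phi^*-zY(1+zq)^{-1}Y'.
\end{equation}
To estimate the last four terms, we use the vanishing moments of the eigenfunctions.

\begin{lemma}\label{lem-eig}
Let $u,u'\in\ker K$ and $v=R_0(z)u_0$. There are constants $c_1,c_2,c_3$ and a function $v^0\in L^2_{-10}$ such that
\begin{itemize}
\item[(a)] $v=c_1g+v^0+O_2(|\lambda|)$ in $L^2_{-10}$;
\item[(b)] $v(x)=c_2L_x+e_xO_2(\omega_x)+O_2(1)$ for real $z$, uniformly in $x$;
\item[(c)] $\la u'_0,R_0(z)u_0\ra=c_3g+O_2(1)$.
\end{itemize}
The same holds for the complex conjugates of $u_0$ and $u_0'$.
\end{lemma}

\begin{proof}
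Let $h=(Vu)_0=\Delta u_0$. By Proposition \ref{prop-bound}, $h(w)=O(\la w\ra^{-N})$ and $\int h=\int wh=0$. Hence
$$v(x)=-z^{-1}\big((R_0(z)-G_0)h\big)(x)=-z^{-1}\int\sH_1(\lambda|x-w|)h(w)\,dw.$$
Part (a) follows from $\sH_1(\lambda r)=zr^2(a_1+b_1\log(\lambda r))+O_2(|\lambda|^3r^3)$, because $\int|x-w|^2h(w)\,dw$ does not depend on $x$.

For (b), let $\mathsf S(\zeta)=\sH_1'(\zeta)/\zeta+\sH(\zeta)/2$. Bessel's equation gives $\sH_1''=-\mathsf S-\sH/2$. Apply Taylor's formula in $w$ to second order, as in \cite{CLSY}. The terms of order zero and one integrate to zero, and we obtain
$$v(x)=\int\!\!\int_0^1(1-\theta)\Big[\tfrac12\sH+\cos(2\vartheta)\,\mathsf S\Big](\lambda|x-\theta w|)\,d\theta\;|w|^2h(w)\,dw,$$
where $\vartheta$ is the angle between $w$ and $x-\theta w$.

The leading logarithms in $\mathsf S$ cancel at $\zeta=0$, and $\mathsf S=\sH/2+\sH'/\zeta+1/(2\pi\zeta^2)$. It follows that
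$$\mathsf S(\lambda|x-\theta w|)=O_2(1)+e_xO_2(\omega_x\la w\ra^3).$$
For the other term, write $\sH(\lambda|x-\theta w|)=\alpha_x+\beta_x(\theta w)$ and use Lemma \ref{lem-Taylor}(iii), together with $\int m_x(\theta w)|w|^2|h(w)|\,dw\lesssim\theta^{-1/2}$. This proves (b).

For (c), put $h'=\Delta u_0'$. In polar Fourier coordinates the left side is $\int_0^\infty m(s)(s-z)^{-1}ds$, where $m\in L^1$. Here $s^2m(s)$ is a constant times the mean of $\overline{\widehat{h'}}\,\widehat h$ over $|\xi|^2=s$. This mean is a smooth function of $s\ge0$ and is $O(s^2)$. So $m$ is smooth on $[0,\infty)$, and the integral equals $-m(0)\log(-z)+O_2(1)$.
\end{proof}

Let $u\in\ker K$, and write $\widetilde\cR u=\cR_0u-\cR_0\widetilde T\cR_0u$. By (b) and Lemma \ref{lem-Taylor}(i), each $(\cR_0u)_k(x)$ is a sum of good and logarithmic terms.

By (a) and (F1), the mode $j$ of $\cR_0u$, viewed in $L^2_{-10}$, has the form
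$$c_1g\,\delta_{j0}+\beta^0+O_2(|\lambda|),$$
with bounds that decay rapidly in $j$. Up to a constant factor in the first term, this is the decomposition of $f_y$ used in Section \ref{sec-2d}, with $r_y=e_y=\omega_y=\chi_y=1$. The argument given there, with $\widetilde T$ in place of $D$, shows that $(\cR_0\widetilde T\cR_0u)_k(x)$ is also a sum of good and logarithmic terms.

In the same way, and by (c), this holds for $q$ and for the modes of $Y$ and $Y'$. All bounds decay rapidly in the mode index. In particular, $q=O_2(|g|)$, and the modes of $Y$ have the form $e_xO_2(\omega_x)+O_2(|g|)$, with the analogous form for $Y'$.

The last term of \eqref{pole} is therefore good, thanks to its factor $z$. The three preceding terms are sums of good and logarithmic terms, since the modes of $\Phi$ are bounded and decay rapidly in the index. The sum of these four terms equals $\widetilde\cE-(\cE-P_0/E)$, so \eqref{low} follows.

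Finally, (a) and (c) hold for complex $z$. So the right side of \eqref{pole} is bounded from $\cH_{10}$ to $\cH_{-10}$ by a power of $|g|$. This gives \eqref{dom} and completes the proof of Theorem \ref{thm-low}. \qed

\section{High energy dispersive estimates}\label{sec-high}

The operator $\cR^\sharp T^\sharp\cR^\sharp$ is a signed sum of the Born terms $\mathcal B_m=\cR^\sharp(W\cR^\sharp)^m$, $1\le m\le6$.

\begin{proposition}\label{prop-high}
For $1\le m\le6$ and $\sigma>0$,
$$\sum_k\sup_{x,y}\Big|\int_\R e^{-i\sigma E}(\mathcal B_m)_{k0}(E;x,y)\,dE\Big|\lesssim\sigma^{-\frac n2}.$$
The same bound holds for the truncated integrals, uniformly in the truncation.
\end{proposition}

\begin{proof}
Let $k_0=0$, let $k_1,\dots,k_m\in\Z$, and put $\kappa=1+\max|k_l|$. We first show that for all $r_0,\dots,r_m>0$,
\begin{equation}\label{Born}
\Big|\int e^{-i\sigma E}\prod_{l=0}^m\big(1-\chi(E+k_l)\big)R_0(E+k_l;r_l)\,dE\Big|\lesssim\kappa^2\sigma^{-\frac n2}\prod_{l=0}^m\big(1+r_l^{-\frac{n-1}2}\big).
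\end{equation}
The support of the integrand is covered by two families of intervals. The first consists of the $4\kappa$ intervals $[p+\frac14,p+\frac34]\subset[-2\kappa,2\kappa]$ with $p\in\Z$. The second consists of the dyadic intervals $\pm[2^N\kappa,2^{N+1}\kappa]$ with $N\ge1$.

On each such interval $J$, every $E+k_l$ has constant sign and $\nu\le|E+k_l|^{1/2}\le\mu$. Here $\nu=\frac12$ and $\mu^2=3\kappa$ for the first family, and $\nu\approx\mu\approx(2^N\kappa)^{1/2}$ for the second. By \eqref{symb} the integrand is $e^{i\phi}a$, with the concave phase
$$\phi=-\sigma E+\sum_{E+k_l>0}r_l\sqrt{E+k_l},$$
and
$$\|a\|_{L^\infty(J)}+\|a'\|_{L^1(J)}\lesssim A:=\nu^{\frac{(m+1)(n-3)}2}\prod_lr_l^{-\frac{n-1}2}.$$

If every $r_l$ occurring in $\phi$ is at most $\sigma\nu/(m+1)$, then $\phi'\le-\sigma/2$. The integral over $J$ is then bounded by a constant times
$$A\min\{|J|,\sigma^{-1}\}\lesssim A\mu^{2-n}\sigma^{-n/2}.$$
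Otherwise some such $r_l$ exceeds $\sigma\nu/(m+1)$, and $|\phi''|\ge r_l/(4\mu^3)$. The integral is then bounded by a constant times
$$A\mu^{\frac32}r_l^{-\frac12}\lesssim\mu^{\frac32}(\sigma\nu)^{-\frac n2}\nu^{\frac{(m+1)(n-3)}2}\prod_{l'\ne l}r_{l'}^{-\frac{n-1}2}.$$
In both cases the powers of $\mu$ and $\nu$ amount to $O(\kappa)$ for the first family and to $O(\mu^{-1/2})$ for the second. Summing over $J$ gives \eqref{Born}. The bounds are unchanged on subintervals, which covers the truncated integrals.

The kernel of $(\mathcal B_m)_{k0}$ is obtained by setting $k_m=k$, integrating the product in \eqref{Born} against the kernels of the operators $W_{k_lk_{l-1}}$, and summing over $k_1,\dots,k_{m-1}$. By \eqref{V} and the bound on $\Pi$, the kernel of $W_{kj}$ is a measure such that
$$\sup_{x,y}\iint\big(1+|x-w|^{-\frac{n-1}2}\big)\big(1+|w'-y|^{-\frac{n-1}2}\big)\,|W_{kj}|(dw,dw')\le C_N\la k-j\ra^{-N}.$$
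We apply this at each vertex in turn. Since $\kappa\lesssim\prod_l\la k_l-k_{l-1}\ra$, the sum over $k_1,\dots,k_m$ converges.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proof}

The finiteness of the rank of $P_d$ is part of Proposition \ref{prop-bound}.

\subsection{The decay estimates}
Assume the hypothesis of Theorem \ref{thm-low}. For $\sigma>0$ put
$$\mathcal U(\sigma)=e^{-i\sigma(K-i\Pi)}(1-\Pi_0).$$
Take $\varphi,\varphi'\in C_c^\infty(\R^n)$, and regard $\varphi$ as an element of $\cH$ that is constant in $t$. By \eqref{How},
\begin{equation}\label{damped}
(\mathcal U(\sigma)\varphi)(t)=U(t,s)\big(P_c(s)+e^{-\sigma}\Pi(s)\big)\varphi,\qquad s=t-\sigma.
\end{equation}
The pairing of \eqref{damped} with $\varphi'$ is continuous in $t$. Its Fourier coefficients are $c_k(\sigma)=\la\varphi',\mathcal U(\sigma)_{k0}\varphi\ra$. For $\Im z>0$,
$$F_k(z):=i\int_0^\infty e^{i\sigma z}c_k(\sigma)\,d\sigma=\Big\la\varphi',\Big[\cR_W(z)+\sum_j\frac{P_j}{z-j}\Big]_{k0}\varphi\Big\ra.$$

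Each operator $A$ in \eqref{split} satisfies $A_{k0}(E+j)=A_{k+j,j}(E)$. For $\cR_W$ this also holds at complex energies, and $(P_j)_{k0}=(P_0)_{k+j,j}$. By Theorem \ref{thm-exp}(i) and \eqref{dom}, $F_k$ therefore extends continuously to $\R\setminus\Z$, and
$$|F_k(z)|\lesssim\operatorname{dist}(z,\Z)^{-1/2},\qquad 0\le\Im z\le1.$$
Dominated convergence now gives, in the sense of distributions on $\sigma>0$,
$$c_k(\sigma)=\frac1{2\pi i}\int_\R e^{-i\sigma E}F_k(E)\,dE.$$

Insert \eqref{split}, and decompose $\cE$ by means of the partition $(\psi_0+\psi_1)(E-j)$. The free term is bounded by \eqref{free}, and the Born terms by Proposition \ref{prop-high}. After the translation $E\mapsto E+j$, what remains are the integrals in \eqref{low} and, for $n=2$, the terms
$$\la\varphi',(P_0)_{k+j,j}\varphi\ra\int e^{-i\sigma E}\,\frac{1-\psi_0(E)}E\,dE.$$
The last integral is $O(\sigma^{-1})$ by one integration by parts. The supremum norms of the kernels of $(P_0)_{kj}$ are summable by Proposition \ref{prop-bound}. Since each $c_k$ is continuous, we conclude that for every $\sigma>0$,
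$$\sum_k|c_k(\sigma)|\lesssim\sigma^{-n/2}\|\varphi\|_{L^1}\|\varphi'\|_{L^1}.$$

Thus the $L^\infty$ norm of \eqref{damped} is $O(\sigma^{-n/2}\|\varphi\|_{L^1})$ for every $t$. The kernel of $U(t,s)\Pi(s)$ is uniformly bounded, and $e^{-\sigma}\lesssim\sigma^{-n/2}$. This proves \eqref{main1} and \eqref{main2} for $t>s$. The case $t<s$ follows by taking adjoints. \qed

\subsection{Failure in the presence of a $p$-wave resonance}
Suppose that $u$ is a $p$-wave resonance and that \eqref{main2} holds. Put $u^R=\chi(|x|/R)u$ and
$$h^R=(i\partial_t+\Delta-V)u^R=[\Delta,\chi(|x|/R)]u.$$
By Proposition \ref{prop-bound}(ii), uniformly in $t$ and $R\ge2$,
$$\|u^R(t)\|_{L^1}\lesssim R,\qquad \|h^R(t)\|_{L^1}+\|h^R(t)\|_{L^2}\lesssim R^{-1}.$$
Duhamel's formula gives
$$P_c(0)u^R(0)=U(0,-R^2)P_c(-R^2)u^R(-R^2)-i\int_{-R^2}^0U(0,s)P_c(s)h^R(s)\,ds.$$
Pair this with $\varphi\in C_c^\infty$. Using unitarity for $|s|\le1$ and \eqref{main2} otherwise, we get
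$$|\la\varphi,P_c(0)u^R(0)\ra|\le C_\varphi R^{-1}\log R.$$
Hence $P_d(0)u^R(0)\to u(0)$ in distributions as $R\to\infty$. The range of $P_d(0)$ is finite dimensional, so it is closed under this convergence, and $u(0)\in L^2$. But $u(0)-u_0\in L^2$ and $u_0\notin L^2$. This contradiction completes the proof of Theorem \ref{thm2}. \qed

\section{Appendix}

We prove Proposition \ref{prop-bound} and Theorem \ref{thm-exp}. Throughout, $W=V-i\Gamma$, where $\Gamma\ge0$ and $\|\Gamma\|_{(N)}<\infty$ for all $N$. The energy $z$ lies in a small closed upper half-disc centered at $E_0\in[0,1)$.

\subsection{A reference resolvent and the flux inequality}
If $E_0\ne0$, put $\cR_*=\cR_0$ and $Z=0$. If $E_0=0$, put $\cR_*=\cR_0-Z\Lambda Z^*$, where
$$Z=(\one,x),\quad\Lambda=\operatorname{diag}(g-i,-i)\quad(n=1),\qquad Z=\one,\quad\Lambda=g-i\quad(n=2).$$
Thus $Z^*\rho$ is the vector of the corresponding moments of $\rho_0$. Only the entry $(0,0)$ of $\cR_0$ is changed, and its new kernel is
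$$-\frac12\int_0^{|x-y|}e^{i\lambda s}ds+i(1+xy)\quad(n=1),\qquad G_0(|x-y|)+i+\sH_1(\lambda|x-y|)\quad(n=2).$$
At $z=0$ this entry equals $G_0+iZZ^*$.

By these formulas and (F1), the diagonal entries of $\cR_*$ are compact from $L^2_{10}$ to $L^2_{-10}$, with norms $O(\la k\ra^{-1/2})$. For $E_0=0$, those of $\cR_*(z)-\cR_*(0)$ are $O_2(|\lambda|\la k\ra^{-1/2})$. In particular, $W\cR_*(z)$ is compact on $\cH_N$ for $N\ge10$, and is norm continuous in $z$.

Let $\mathcal Q$ be $\cR_*(E_0)$, or $\cR_0(E)$ with $E\in\R\setminus\Z$. By (F2), $\Im\la\rho,\mathcal Q\rho\ra$ is a sum of nonnegative terms, one for each open mode. For $\mathcal Q=\cR_*(0)$ there is the additional term $|Z^*\rho|^2$. If $\rho=Wu$ with $u=f-\mathcal Q\rho$, then
\begin{equation}\label{flux0}
\Im\la\rho,f\ra=\la\Gamma u,u\ra+\Im\la\rho,\mathcal Q\rho\ra.
\end{equation}
If $W$ and $\mathcal Q$ are replaced by their adjoints, the right side changes sign. So we have the flux inequality
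\begin{equation}\label{flux}
\Im\la\rho,\mathcal Q\rho\ra\le|\la\rho,f\ra|\qquad\text{if }\rho=W(f-\mathcal Q\rho)\text{ or }\rho=W^*(f-\mathcal Q^*\rho).
\end{equation}
Whenever $S=(1+W\mathcal Q)^{-1}W$ exists, this applies to $\rho=Sf$ and to $\rho=S^*f$.

\subsection{Bound states and resonances}

\begin{lemma}\label{lem-ker}
For $N\ge10$, the map $u\mapsto Vu$ is a bijection from $\{u\in\cN(E_0):\Gamma u=0\}$ onto the kernel of $1+W\cR_*(E_0)$ in $\cH_N$. Moreover, statements (i) and (ii) of Proposition \ref{prop-bound} hold.
\end{lemma}

\begin{proof}
Let $\rho$ lie in the kernel and put $u=-\cR_*(E_0)\rho$, so that $\rho=Wu$. The operator $\cR_*$ gains a factor $\la k\ra^{-1/2}$. The operator $W$ preserves polynomial weights in $k$ and gains every weight in $x$. By iteration, $\rho$ is rapidly decreasing.

Identity \eqref{flux0} with $f=0$ shows that $\Gamma u=0$, that $Z^*\rho=0$, and that $\hat\rho_k$ vanishes on $|\xi|^2=E_0+k$ whenever $E_0+k>0$. Hence $\rho=Vu$ and $(K-E_0)u=0$. By (F2), the part of $u$ outside the threshold mode is rapidly decreasing. By the equation, so is its Laplacian.

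If $E_0=0$, then $u_0=-G_0\rho_0$. For $n=1$ the two vanishing moments give
$$u_0(x)=\int_x^\infty(w-x)\rho_0(w)\,dw=\int_{-\infty}^x(x-w)\rho_0(w)\,dw,$$
which decays rapidly. For $n=2$, $u$ grows at most logarithmically, so $\rho_0=O(\la x\ra^{-N})$ for every $N$. Expanding the logarithm and using $\int\rho_0=0$, we find for large $|x|$ that
$$u_0(x)=-\frac{x\cdot\int w\rho_0(w)\,dw}{2\pi|x|^2}+O(|x|^{-2}),\qquad \nabla u_0=O(|x|^{-2}).$$
Thus $u\in\cN(E_0)$, and $u$ has the properties (i) and (ii).

Conversely, let $u\in\cN(E_0)$ satisfy $\Gamma u=0$, and put $\rho=Vu$. If $E_0+k\ne0$, then $u_k\in L^2$ and $(|\xi|^2-E_0-k)\hat u_k=-\hat\rho_k$. The smooth function $\hat\rho_k$ must then vanish on $|\xi|^2=E_0+k$, and so $u_k=-R_0(E_0+k)\rho_k$ by (F2).

In the threshold mode, $u_0+G_0\rho_0$ is harmonic and tempered, hence a polynomial. The behavior of $u_0$ and $G_0\rho_0$ at infinity forces both this polynomial and $Z^*\rho$ to vanish. Hence $u=-\cR_*(E_0)\rho$, and $\rho$ lies in the kernel. Taking $\Gamma=0$ gives (i) and (ii) for all of $\cN(E_0)$.
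\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bound}]
Take $\Gamma=0$. By Lemma \ref{lem-ker} and compactness, $\dim\cN(E_0)<\infty$. The eigenvalues of $K$ are invariant under integer shifts. So it remains to show that they do not accumulate at any $E_0\in[0,1)$.

Put $d=\dim\cN(E_0)+2$, and work in $\cH_N$ with $N$ large in terms of $d$. Choose an operator $F$ of rank $\dim\cN(E_0)$ such that $M(z)=1+V\cR_*(z)+F$ is invertible at $E_0$. Then
$$1+V\cR_0(z)=M(z)(1+B(z)),\qquad B=M^{-1}(VZ\Lambda Z^*-F),$$
and $B$ has rank at most $d$.

Let $\zeta=\sqrt{z-E_0}$. By (F1), the explicit threshold kernels and the Neumann series for $M^{-1}$, there are polynomials $Q_p$ such that
$$\det(1+B(z))=\sum_{p=-1}^{2d}\zeta^pQ_p(\log\zeta)+o(|\zeta|^{2d}).$$
For $z=E_0+i\varepsilon$, the operator $(1+B)^{-1}=(1-V(K-z)^{-1})M$ has norm $O(\varepsilon^{-1})$. At most $d$ eigenvalues of $1+B$ differ from $1$, so $|\det(1+B)|\gtrsim\varepsilon^d$ at these points. Hence not all $Q_p$ vanish.

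The first nonzero term dominates the expansion. So $1+V\cR_0(z)$ is invertible for all $z\ne E_0$ near $E_0$, including real $z$. By Lemma \ref{lem-ker} and periodicity, no such $z$ is an eigenvalue.
\end{proof}

\subsection{Proof of Theorem \ref{thm-exp}}

\emph{Step 1. The reference operator.} By Lemma \ref{lem-ker} and the Fredholm alternative,
$$T_*(z)=(1+W\cR_*(z))^{-1}W$$
exists and is bounded from $\cH_{-10}$ to $\cH_{10}$ for $z$ near $E_0$.

Translation in $t$ by $\theta$ commutes with $\cR_*$, and it conjugates $W$ to an operator that depends smoothly on $\theta$. So the conjugate of $T_*$ is smooth in $\theta$, uniformly in $z$. This means that the entries of $T_*$ decay rapidly in $k-j$. The identity
$$T_*=W-W\cR_*W+W\cR_*T_*\cR_*W$$
improves the spatial weights, and we get $\|T_*(z)\|_{(N)}\le C_N$ for all $N$.

Next, $T_*(z)-T_*(z')=-T_*(z)(\cR_*(z)-\cR_*(z'))T_*(z')$. So $T_*$ inherits the regularity of $\cR_*$ in each of these norms. This proves (i). For $E_0=0$ it gives $T_*(z)=T_*(0)+O_2(|\lambda|)$.

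\emph{Step 2. Summability.} We have
$$T_*=\sum_{m=0}^5(-1)^mW(\cR_*W)^m+T_*(\cR_*W)^6.$$
The last term contains six factors $\cR_*$, so its entries are $O(d_{kj})$. The sum differs from $\Xi T^\sharp\Xi$ by finitely many products, each containing a diagonal factor supported in the modes $0$ and $-1$. The entries of such products decay rapidly in both indices.

The same reasoning applies to derivatives and differences. Hence, in the norm $\|\cdot\|_d$, the operator $T_*-\Xi T^\sharp\Xi$ is $C^2$ if $E_0\ne0$. If $E_0=0$, it equals its value at $0$ plus $O_2(|\lambda|)$.

Now let $E_0=0$ and $\tau(z)=Z^*T_*(z)Z$. The operator $1+W\cR_0$ is invertible exactly when $1+\tau(z)\Lambda$ is, and then
\begin{equation}\label{Wood}
T=T_*-T_*Z\Lambda\big(1+\tau(z)\Lambda\big)^{-1}Z^*T_*.
\end{equation}
The ranges of $T_*Z$ and $T_*^*Z$ are rapidly decreasing. So the expansions of the last term obtained below hold with rapid decay in both indices, and in particular in $\|\cdot\|_d$. The assertions on $D$ thus follow together with those on $T$.

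\emph{Step 3. Dimension two.} Put $T_0=T_*(0)$, so that $\tau(z)=\tau+O_2(|\lambda|)$. For small $z\neq0$, the number $|1+\tau(z)\gamma|$ is comparable to $|g|$ if $\tau\ne0$, and to $1$ if $\tau=0$. Replacing $T_*(z)$ by $T_0$ in \eqref{Wood} therefore causes an error $O_2(|\lambda||g|^2)$. This gives the expansion in (iii).

If $\tau=0$, apply \eqref{flux} with $\mathcal Q=\cR_*(0)$ and $f=\one$ to $\rho$ and to $\rho'$. Its right side is $|\tau|=0$, and \eqref{nonrad} follows.

\emph{Step 4. Dimension one: the order of the singularity.} Let $\lambda>0$ be small, and suppose that $\rho=W(f-\cR_0\rho)$. We measure $\rho$ in $\cH_{10}$ and $f$ in $\cH_{-10}$. The term of the mode $0$ in \eqref{flux} gives
$$\Big|\int\cos(\lambda x)\rho_0\Big|^2+\Big|\int\sin(\lambda x)\rho_0\Big|^2\le2\lambda|\la\rho,f\ra|.$$
By Taylor's formula,
\begin{equation}\label{mom}
|\la\one,\rho\ra|+\lambda|\la x,\rho\ra|\lesssim\lambda^{1/2}|\la\rho,f\ra|^{1/2}+\lambda^2\|\rho\|.
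\end{equation}
Since $\rho=T_*(f-Z\Lambda Z^*\rho)$, we deduce that
$$\|\rho\|\lesssim\|f\|+\lambda^{-1/2}\|f\|^{1/2}\|\rho\|^{1/2}+\lambda\|\rho\|.$$
Hence $\|\rho\|\lesssim\lambda^{-1}\|f\|$. By the Fredholm alternative, $T$ exists for small $\lambda>0$, and $T=O(\lambda^{-1})$. The identity $(1+\tau(z)\Lambda)^{-1}=1-Z^*TZ\Lambda$ then gives $|\det(1+\tau(z)\Lambda)|\gtrsim\lambda^4$.

Let $\mathcal A$ be the class of functions of $\lambda$ on a small closed quarter-disc that are holomorphic inside and whose derivatives all extend continuously to the boundary. An element of $\mathcal A$ that vanishes at $0$ is $\lambda$ times another element. By Step 1, $T_*\in\mathcal A$ in every norm $\|\cdot\|_{(N)}$.

The function $\lambda\det(1+\tau(z)\Lambda)$ belongs to $\mathcal A$, and by the lower bound above it vanishes at most to finite order at $0$. By \eqref{Wood}, $\lambda^p(T-T_*)\in\mathcal A$ for some integer $p$. Since $T=O(\lambda^{-1})$ on the positive axis, we may take $p=1$. This gives the expansion in (ii).

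\emph{Step 5. Dimension one: the cancellations.} Let $\lambda>0$, and let $\rho$ be $Tf$ or $T^*f$. In both cases \eqref{flux} and \eqref{mom} hold, and $\|\rho\|\lesssim\lambda^{-1}\|f\|$. For $k\ge1$ we have $\sqrt{k+\lambda^2}=\sqrt k+O(\lambda^2)$. So the term of the mode $k$ in \eqref{flux} gives
\begin{equation}\label{open}
|\la\eta,\rho\ra|\le C_\eta\big(|\la\rho,f\ra|^{1/2}+\lambda\|f\|\big).
\end{equation}
By \eqref{mom}, this also holds for $\eta=\one$. For fixed $f$ the right side is $O(\lambda^{-1/2})$. Hence $T_{-1}^*\eta=T_{-1}\eta=0$.

Finally take $f=\one$. Then \eqref{mom} reads $|\la\one,\rho\ra|\lesssim\lambda^{1/2}|\la\one,\rho\ra|^{1/2}+\lambda$, so $\la\one,\rho\ra=O(\lambda)$. Now \eqref{open} gives $\la\eta,\rho\ra=O(\lambda^{1/2})$. Letting $\lambda\to0$, we obtain $\la\eta,T_0\one\ra=\la\eta,T_0^*\one\ra=0$. This proves \eqref{cancel}. \qed

\end{document}
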